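\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cO{\mathcal{O}}
\newcommand\cB{\mathcal{B}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\setcounter{tocdepth}{1}

\title{Vinogradov's mean value theorem over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the solutions of Vinogradov's system when the variables range over a lattice in an arbitrary commutative $\QQ$-algebra. This covers all translation-dilation invariant systems. We prove an upper bound whose exponent is a maximum over pairs of subspaces. The bound is sharp whenever the maximum is attained over $\QQ$, and it always becomes sharp after a finite extension of the ground field.

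In particular, we determine the exponent for $\ZZ[t]$ modulo any monic polynomial $g$, a problem suggested by Wooley, who treated $g=t^2$. In degree at least three, the analogue of the main conjecture holds if and only if $g$ is cube-free. We also prove the main conjecture for polynomials of bounded degree in $\ZZ[t]$. The proofs rest on a $p$-adic decoupling inequality, which we obtain by an entropy argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $A$ be a commutative $\QQ$-algebra, let $\omega_1,\dots,\omega_d\in A$ be linearly independent, and let $V$ be their $\QQ$-span. For $X\ge1$, let $\cB(X)$ be the set of all $a_1\omega_1+\dots+a_d\omega_d$ with integers $|a_i|\le X$. Given positive integers $s$ and $k$, we study the number $J(X)$ of solutions of
\begin{equation}\label{eq:system}
 x_1^j+\dots+x_s^j=x_{s+1}^j+\dots+x_{2s}^j\qquad(1\le j\le k)
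\end{equation}
with $x_1,\dots,x_{2s}\in\cB(X)$.

Written in coordinates, \eqref{eq:system} is a translation-dilation invariant system in the sense of Parsell, Prendiville and Wooley \cite{PPW}. That is, it consists of the additive equations attached to a set of forms which, together with the constants, span a space closed under differentiation. Conversely, every such system without redundant variables arises in this way: take for $A$ the ring of differential operators with constant coefficients, modulo those that annihilate the space.

For $A=\QQ$, the main conjecture $J(X)\ll X^\eps(X^s+X^{2s-k(k+1)/2})$ was proved by Wooley \cite{W16} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} in general. Wooley \cite{W19} extended it to number fields. For general systems, \cite{PPW} gives the sharp exponent once $s$ is large. Sharp exponents for all $s$ are known for the Parsell--Vinogradov systems, by Bourgain, Demeter and Guo \cite{BDGuo} and Guo and Zhang \cite{GZ}, and for a wider class of monomial systems, by Guo and Zorin-Kranich \cite{GZK}. For $k=2$, Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ} found the sharp real decoupling exponent of every system. Recently, Wooley \cite{W26a} developed efficient congruencing in $\ZZ[t]/(t^2)$, where the estimate for \eqref{eq:system} also follows from \cite{GZK}. He applied this estimate to an incomplete Vinogradov system \cite{W26b}, and suggested in \cite{W26a} that the theory should extend to moduli of higher degree.

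We treat all algebras and all $k$ at once. For a field $L\supseteq\QQ$ and subspaces $W\subseteq U\subseteq V\otimes L$, let $WU^{j-1}$ be the subspace of $A\otimes L$ spanned by the products $wu_1\cdots u_{j-1}$ with $w\in W$ and $u_i\in U$. Put
\begin{equation}\label{eq:E}
 E_L:=d+\max_{W\subseteq U\subseteq V\otimes L}\Bigl((s-1)\dim U+s\dim W-\sum_{j=1}^kj\dim (WU^{j-1})\Bigr).
\end{equation}

\begin{theorem}\label{thm:main}
For all $A,\omega_1,\dots,\omega_d,s,k$ as above and every $\eps>0$, we have
\[
 X^{E_\QQ}\ll J(X)\ll X^{E_\CC+\eps}.
\]
The implied constants may depend on everything except $X$.
\end{theorem}

The pair $(U,W)$ accounts for the solutions in which all variables are congruent modulo $U$ and $x_i\equiv x_{s+i}$ modulo $W$. Thus $(V,0)$ gives the diagonal term $X^{sd}$, and $(V,V)$ gives the term predicted by the circle method. Theorem~\ref{thm:main} determines the exponent of $J(X)$ whenever $E_\QQ=E_\CC$. If $E_\QQ<E_\CC$, it leaves a gap, which we do not close. The proof does not use any of the results cited above.

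\subsection{Consequences}
The following statements are deduced in Section~\ref{sec:exponent}. The first gives two general situations in which the upper bound is sharp.

\begin{corollary}\label{cor:sharp}
\leavevmode
\begin{enumerate}
\item If $A$ is the quotient of $\QQ[t_1,\dots,t_r]$ by a monomial ideal and the $\omega_i$ are monomials, then $J(X)=X^{E_\CC+o(1)}$.
\item For arbitrary $A$ and $\omega_i$, there is a number field $K_0$ with the following property. Let $K\supseteq K_0$ be a number field with integral basis $\theta_1,\dots,\theta_n$. Then the counting function for $A\otimes K$ and the elements $\omega_i\otimes\theta_l$ is $X^{nE_\CC+o(1)}$.
\end{enumerate}
\end{corollary}

Next, we consider congruences in $\ZZ[t]$. For $m\ge1$, let
\begin{equation}\label{eq:Em}
 E(m):=\max_{\substack{a,b\in\ZZ_{\ge0}\\a+b\le m}}\Bigl(a+s(2m-2a-b)-\sum_{j=1}^kj\max\{0,m-aj-b\}\Bigr).
\end{equation}

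\begin{theorem}\label{thm:modg}
Let $g\in\ZZ[t]$ be monic of degree $n\ge1$, and let $m_1,\dots,m_r$ be the multiplicities of its distinct complex roots. Let $J_g(X)$ be the number of solutions of \eqref{eq:system} modulo $g$ in integer polynomials of degree less than $n$ with coefficients in $[-X,X]$. With $E:=E(m_1)+\dots+E(m_r)$, we have
\[
 X^E\ll J_g(X)\ll X^{E+\eps}.
\]
\end{theorem}

For example, if $g=t^3$ and $k\ge2$, then $E=\max\{3s,\,4s-3,\,6s-3k(k+1)/2\}$. The middle term has no counterpart for $g=t$ or $g=t^2$.

\begin{corollary}\label{cor:modg}
Let $k\ge3$, and let $m$ be the largest multiplicity of a root of $g$.
\begin{enumerate}
\item The bound $J_g(X)\ll X^\eps(X^{ns}+X^{n(2s-k(k+1)/2)})$ holds for all $s$ if and only if $m\le2$.
\item The bound $J_g(X)\ll X^{n(2s-k(k+1)/2)+\eps}$ holds if and only if
\[
 2s\ge\max\Bigl\{k(k+1),\ 1+\sum_{j=1}^kj\min\{j,m\}\Bigr\}.
\]
\end{enumerate}
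\end{corollary}

Thus the condition $2s>k(k+1)(2k+1)/6$ suffices in (2) for every modulus, whatever its degree, and it is necessary when $m\ge k$. If there is no modulus, only the two classical terms occur.

\begin{theorem}\label{thm:poly}
The number of solutions of \eqref{eq:system} in integer polynomials of degree at most $e$ with coefficients in $[-X,X]$ is
\[
 \ll X^\eps\Bigl(X^{s(e+1)}+X^{2s(e+1)-\sum_{j=1}^kj(je+1)}\Bigr).
\]
\end{theorem}

Evaluation at $e+1$ integers reduces the range $s\le k(k+1)/2$ to the classical case. Theorem~\ref{thm:poly} shows that, for large $e$ and $k$, diagonal behaviour persists until $s$ is about $k^3/3$.

\subsection{Decoupling over the \texorpdfstring{$p$}{p}-adic integers}
Fix a prime $p>k$ and a real number $q\ge2$. A \emph{system in $d$ variables} is a $\ZZ_p$-module $\cP=\cP_1\oplus\dots\oplus\cP_k$ of polynomials with three properties:
\begin{itemize}
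\item $\cP_j$ consists of all forms with coefficients in $\ZZ_p$ that lie in some $\QQ_p$-space of forms of degree $j$;
\item $\cP_1$ contains the $d$ coordinate functions;
\item for $j\ge2$, the first partial derivatives of the elements of $\cP_j$ lie in $\cP_{j-1}$.
\end{itemize}
Let $\kappa$ be a field of characteristic $p$. By the first property, $\cP_j\otimes\kappa$ is a space of forms over $\kappa$. For subspaces $W\subseteq U\subseteq\kappa^d$, let $c_j(U,W)$ be the codimension in $\cP_j\otimes\kappa$ of the space of all $\phi$ such that $\partial_w\phi$ restricts to the zero polynomial on $U$ for every $w\in W$. Define
\begin{equation}\label{eq:eta}
 \eta=\eta(\cP):=\max_{\kappa,U,W}\Bigl(\Bigl(\frac q2-1\Bigr)\dim U+\frac q2\dim W-\sum_{j=1}^kj\,c_j(U,W)\Bigr).
\end{equation}
Taking $U=0$ shows that $\eta\ge0$.

Let $\psi$ be a character of $\QQ_p$ with kernel $\ZZ_p$. We consider finite sums
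\[
 f(\alpha)=\sum_{x\in\ZZ_p^d}a_x\psi(\alpha(x))\qquad(\alpha\in\cP\otimes\QQ_p)
\]
with complex coefficients $a_x$, and write $f_S$ for the part of the sum with $x\in S$. Let $B_c:=p^{-c}\cP$, and let $\|\cdot\|_c$ be the $L^q$-norm for the Haar probability measure on $B_c$. A \emph{ball of level $h$} is a coset of $p^h\ZZ_p^d$ in $\ZZ_p^d$. We put
\[
 \Sigma_{h,c}(f):=\sum_{I\text{ of level }h}\|f_I\|_c^q,
\]
and let $D(H)=D_\cP(H)$ be the least number such that $\|f\|_{kH}^q\le D(H)\,\Sigma_{H,kH}(f)$ for all $f$.

\begin{theorem}\label{thm:dec}
For every system $\cP$ and every $\eps>0$, we have $D(H)\ll p^{(\eta+\eps)H}$.
\end{theorem}

Several ingredients of the proof are borrowed. The division into a broad and a narrow part is due to Bourgain and Guth \cite{BG}. For the narrow part (Section~\ref{sec:narrow}) we adapt the reduction from hypersurfaces to hyperplanes in \cite{GZK}, and we obtain uniformity in the hyperplane by compactness, much as in \cite{GOZZ}. For the broad part we use $L^2$-orthogonality and ball inflation, as in \cite{BD,BDG}. We express ball inflation through the entropy form of the Brascamp--Lieb inequality \cite{CC}.

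What differs from \cite{BDG,GZ,GZK} is the way the broad part is organized. We use no decoupling inequality of lower degree and no intermediate Lebesgue exponents. Instead, we bound the cost of decoupling to each level in terms of the entropies of one probability measure (Lemma~\ref{lem:oneball}). A logarithmic average over the level (Lemma~\ref{lem:broad}) reduces these bounds to a single inequality that involves all orders of tangency together. In Section~\ref{sec:entropy} we show that this inequality is governed by spaces of forms closed under differentiation, so no transversality hypothesis on $\cP$ is needed. Theorem~\ref{thm:dec} is proved in Section~\ref{sec:induction} and Theorem~\ref{thm:main} in Section~\ref{sec:counting}.

\subsection{Further notation}\label{subsec:notation}
We write $v$ for the $p$-adic valuation and $n_j$ for the rank of $\cP_j$. A polynomial over $\ZZ_p$ is \emph{primitive} if one of its coefficients is a unit. The function $\log$ and the Shannon entropy $\Ent$ are taken to base $p$.

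For $\xi\in\ZZ_p^d$, the map $\phi(y)\mapsto\phi(\xi+y)-\phi(\xi)$ is an automorphism of $\cP$ by Taylor's formula. Modulo $p^u\cP$, it depends only on $\xi$ modulo $p^u$. For $0\le l\le k$, keeping only the terms of degree at most $l$ gives a surjection
\[
 \pi_{\xi,l}:\cP\to\cP_1\oplus\dots\oplus\cP_l.
\]

We will often use two remarks about inequalities of the shape $\|f\|^q\le C\sum_I\|f_I\|^q$ that hold for all $f$ whose coefficients are supported in a given set.

First, suppose that such an inequality holds on a compact open subgroup of $\cP\otimes\QQ_p$. A translation of $\alpha$ can be absorbed in the coefficients, so the inequality holds on every coset of the subgroup. It therefore holds on every larger compact subgroup.

Second, the automorphism $\alpha(y)\mapsto\alpha(\xi+p^hy)-\alpha(\xi)$ of $\cP\otimes\QQ_p$ maps $B_{c+kh}$ onto a subgroup containing $B_c$. Hence an inequality on $B_c$ \emph{rescales} to an inequality on $B_{c+kh}$ for sums supported in $\xi+p^h\ZZ_p^d$. In particular,
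\begin{equation}\label{eq:rescale}
 \Sigma_{h,c}(f)\le D(h'-h)\,\Sigma_{h',c}(f)\qquad(h\le h',\ c\ge kh').
\end{equation}
So $D$ is submultiplicative. Since $1\le D(H)\le p^{dH(q-1)}$ by H\"older's inequality, the limit
\begin{equation}\label{eq:gamma}
 \gamma:=\lim_{H\to\infty}H^{-1}\log D(H)
\end{equation}
exists, and Theorem~\ref{thm:dec} asserts that $\gamma\le\eta$.

\section{An entropy inequality}\label{sec:entropy}
In this section and the next, implied constants depend only on $d,k,q$. We put
\[
 \Phi(\delta_1,\dots,\delta_k):=\frac q2\delta_1-\sum_{j=1}^kj\delta_j,\qquad \eta_0:=\eta-\Bigl(\frac q2-1\Bigr)d.
\]
Our first lemma is the entropy form of the known fact that Brascamp--Lieb inequalities on finite abelian groups are extremized by subgroups, see \cite{Christ}. We give a proof by the doubling argument familiar from information theory \cite{GN}.

\begin{lemma}\label{lem:subgroup}
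Let $\pi_1,\dots,\pi_r$ be homomorphisms defined on a finite abelian group $G$, and let $b_0,\dots,b_r\ge0$. Among all random elements $Z$ of $G$, the quantity
\[
 \Lambda(Z):=b_0\Ent(Z)-\sum_{i=1}^rb_i\Ent(\pi_iZ)
\]
attains its maximum at the uniform distribution on some subgroup.
\end{lemma}

\begin{proof}
A maximizer exists by compactness. Let $Z_1,Z_2$ be independent maximizers and $S=Z_1+Z_2$. For any homomorphism $\pi$,
\[
 \Ent(\pi Z_1)+\Ent(\pi Z_2)=\Ent(\pi S)+\Ent(\pi Z_1\mid\pi S)\ge\Ent(\pi S)+\Ent(\pi Z_1\mid S),
\]
with equality if $\pi$ is the identity. Hence $\Lambda(Z_1)+\Lambda(Z_2)$ is at most $\Lambda(S)$ plus an average of the values of $\Lambda$ at the conditional laws of $Z_1$ given $S$. It follows that $S$ is a maximizer.

Now translate a maximizer so that it takes the value $0$ with positive probability. The law of a sum of many independent copies tends to the uniform distribution on the subgroup generated by the support, and $\Lambda$ is continuous.
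\end{proof}

Let $u\ge1$, and let $\Gamma$ be a subgroup with $p^u\cP\subseteq\Gamma\subseteq\cP$. After a choice of $\ZZ_p$-bases, the restriction of $\pi_{\xi,l}$ to $\Gamma$ is given by a matrix with entries in $\ZZ_p[\xi]$. Its minors of order $n_1+\dots+n_l$ are polynomials in $\xi$ of degree at most
\[
 d_0:=k(n_1+\dots+n_k).
\]
Let $g_l$ be the least valuation of a coefficient of one of these minors, and let $g_0:=0$.

\begin{lemma}\label{lem:generic}
We have $\Phi(g_1-g_0,\dots,g_k-g_{k-1})\le\eta_0u$.
\end{lemma}

\begin{proof}
Regard $\xi_1,\dots,\xi_d$ as indeterminates, and let $\cO$ be the localization of $\ZZ_p[\xi]$ at the prime ideal $(p)$. This is a discrete valuation ring with residue field $\kappa=\FF_p(\xi)$, and it is preserved by the derivations $\partial/\partial\xi_i$. Let $\Gamma'\subseteq\cP\otimes\cO$ be the $\cO$-span of the polynomials $\phi(\xi+y)-\phi(\xi)$ with $\phi\in\Gamma$. Let $\Gamma_j\subseteq\cP_j\otimes\cO$ consist of the parts of degree $j$ in $y$ of those elements of $\Gamma'$ that have no terms of lower degree. Then $\Gamma_j\supseteq p^u\cP_j\otimes\cO$. The cokernel of our matrix over $\cO$ has length $g_l$. Filtering it by degree, we see that $(\cP_j\otimes\cO)/\Gamma_j$ has length $g_j-g_{j-1}$.

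Consider the operator that applies $\partial/\partial y_i-\partial/\partial\xi_i$ and then deletes the term constant in $y$. It annihilates the generators of $\Gamma'$, so it preserves $\Gamma'$ by the Leibniz rule. Let $j\ge2$, and apply it to an element with no terms of degree less than $j$ and with part $\phi_j$ in degree $j$. The result has no terms of degree less than $j-1$, and its part in degree $j-1$ is $\partial\phi_j/\partial y_i$. Hence
\begin{equation}\label{eq:stable}
 \frac{\partial}{\partial y_i}\Gamma_j\subseteq\Gamma_{j-1}\qquad(2\le j\le k).
\end{equation}

For $0\le c<u$, let $\cQ_{c,j}$ be the image of $p^{-c}\Gamma_j\cap(\cP_j\otimes\cO)$ in $\cP_j\otimes\kappa$, and let $r_{c,j}$ be its codimension. By the theory of elementary divisors,
\[
 g_j-g_{j-1}=\sum_{c=0}^{u-1}r_{c,j}.
\]
Fix $c$, and let $W\subseteq\kappa^d$ be the common kernel of the linear forms in $\cQ_{c,1}$, so that $\dim W=r_{c,1}$. By \eqref{eq:stable}, all partial derivatives of order $j-1$ of a form $\phi\in\cQ_{c,j}$ lie in $\cQ_{c,1}$. Since $p>k$, this implies $\partial_w\phi=0$ for all $w\in W$. Thus $r_{c,j}\ge c_j(\kappa^d,W)$, and \eqref{eq:eta} with $U=\kappa^d$ gives $\Phi(r_{c,1},\dots,r_{c,k})\le\eta_0$. Summing over $c$ proves the lemma.
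\end{proof}

Let $N:=\binom{d+d_0}{d}$. We call points $\xi_1,\dots,\xi_M\in\ZZ_p^d$ \emph{$L$-spread} if every primitive polynomial of degree at most $d_0$ vanishes modulo $p^L$ at $\xi_\nu$ for fewer than $N$ indices $\nu$. This depends only on the points modulo $p^L$, so we may also speak of $L$-spread balls of level at least $L$.

For a random element $Z$ of $\cP/p^u\cP$ and $\xi\in\ZZ_p^d$, put
\[
 \delta_j(Z,\xi):=un_j-\Ent(\pi_{\xi,j}Z)+\Ent(\pi_{\xi,j-1}Z)\in[0,un_j],
\]
where the maps $\pi_{\xi,l}$ are reduced modulo $p^u$.

\begin{lemma}\label{lem:BL}
For every $\eps>0$ there is $M\ge1$ with the following property. Let $L\ge1$, and let $u$ be large enough in terms of $L,\eps,d,k,q$. If $\xi_1,\dots,\xi_M$ are $L$-spread, then every random element $Z$ of $\cP/p^u\cP$ satisfies
\[
 \frac1M\sum_{\nu=1}^M\Phi\bigl(\delta_1(Z,\xi_\nu),\dots,\delta_k(Z,\xi_\nu)\bigr)\le(\eta_0+\eps)u.
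\]
\end{lemma}

\begin{proof}
Since $\pi_{\xi,k}$ is bijective, the $\nu$-th summand differs by a constant from
\[
 k\Ent(Z)-\frac q2\Ent(\pi_{\xi_\nu,1}Z)-\sum_{l=1}^{k-1}\Ent(\pi_{\xi_\nu,l}Z).
\]
By Lemma~\ref{lem:subgroup}, we may assume that $Z$ is uniform on a subgroup $\Gamma/p^u\cP$. Then
\[
 \sum_{j\le l}\delta_j(Z,\xi)=\log[\pi_{\xi,l}\cP:\pi_{\xi,l}\Gamma],
\]
which is the least valuation at $\xi$ of the minors used to define $g_l$. This number is always at least $g_l$. One of the minors is $p^{g_l}$ times a primitive polynomial, so the number is at most $g_l+L$ at all but fewer than $N$ of the points $\xi_\nu$.

By Lemma~\ref{lem:generic}, all but at most $kN$ summands are therefore at most $\eta_0u+O(L)$. The others are $O(u)$. So the average is at most $\eta_0u+O(L+u/M)$, and it suffices to take first $M$ and then $u$ large.
\end{proof}

\section{The broad part}\label{sec:broad}
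Fix $H\ge1$ and a sum $f$. All integrals in this section refer to the Haar probability measure on $\Omega:=B_{kH}$. The functions that occur are constant on the finitely many cosets of $B_0$.

Let $Y\subseteq\Omega$ be a union of such cosets with $\int_Y|f|^q>0$, and let $\alpha$ be a random element of $\Omega$ with density proportional to $1_Y|f|^q$. For subgroups $B_0\subseteq\Gamma\subseteq\Omega$, put
\[
 \Delta(\Gamma):=\log[\Omega:\Gamma]-\Ent(\alpha\bmod\Gamma).
\]
Then $\Delta(\Omega)=0$, and the definition of the density gives
\begin{equation}\label{eq:exact}
 \log\int_Y|f|^q=\EE\log|f(\alpha)|^q-\Delta(B_0).
\end{equation}

\begin{lemma}\label{lem:gibbs}
Let $B_0\subseteq\Gamma\subseteq\Gamma'\subseteq\Omega$ be subgroups. Let $F\ge0$ be $\Gamma$-invariant with $F(\alpha)>0$ almost surely, and let $F'$ be obtained by averaging $F$ over the cosets of $\Gamma'$. Then
\[
 \EE\log F(\alpha)-\Delta(\Gamma)\le\EE\log F'(\alpha)-\Delta(\Gamma').
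\]
\end{lemma}

\begin{proof}
Condition on $\alpha$ lying in a given coset of $\Gamma'$. Suppose that the cosets of $\Gamma$ inside it have conditional probabilities $\mu_i$, and that $F$ takes the values $F_i$ on them. By Jensen's inequality,
\[
 \sum_{\mu_i>0}\mu_i\log\frac{F_i}{\mu_i}\le\log\sum_iF_i=\log[\Gamma':\Gamma]+\log F'(\alpha).
\]
Taking expectations gives the result.
\end{proof}

Let $u\ge1$, let $\tau$ be a ball of level $u$, and let $\xi\in\tau$. For integers $0\le i\le kH/u-1$ and $0\le l\le k$, define
\[
 \Gamma_{i,l}:=B_{iu}+p^{-(i+1)u}\ker\pi_{\xi,l}.
\]
These groups do not depend on the choice of $\xi\in\tau$, and
\[
 B_{iu}=\Gamma_{i,k}\subseteq\dots\subseteq\Gamma_{i,0}=B_{(i+1)u}.
\]
We put
\[
 \delta_j^\tau(i):=\Delta(\Gamma_{i,j})-\Delta(\Gamma_{i,j-1}).
\]
Conditionally on its coset modulo $B_{(i+1)u}$, and after a translation, $\alpha$ defines a random element $Z$ of $B_{(i+1)u}/B_{iu}\cong\cP/p^u\cP$. The number $\delta_j^\tau(i)$ is the mean of $\delta_j(Z,\xi)$ over this conditioning. In particular, it lies in $[0,un_j]$.

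\begin{lemma}\label{lem:oneball}
Suppose that $|f|\le p^{2du}|f_\tau|$ on $Y$. For every integer $1\le n\le H/u$, we have
\[
 \log\frac{\int_Y|f|^q}{\Sigma_{nu,kH}(f)}\le 2qdu+\Bigl(\frac q2-1\Bigr)dnu+\frac q2\sum_{0\le i<n}\delta_1^\tau(i)-\sum_{j=1}^k\sum_{0\le i<jn}\delta_j^\tau(i).
\]
\end{lemma}

\begin{proof}
Let $I$ be a ball of level $h$ and $\xi'\in I$. Every $\phi\in\ker\pi_{\xi',l}$ is constant modulo $p^{(l+1)h}$ on $I$. Hence
\begin{equation}\label{eq:inv}
 |f_I|\ \text{ is invariant under }\ p^{-(l+1)h}\ker\pi_{\xi',l}.
\end{equation}

We first pass from $f_\tau$ to a square function. For $1\le i\le n$, let $S_i$ be the sum of $|f_I|^2$ over the balls $I\subseteq\tau$ of level $iu$, so that $S_1=|f_\tau|^2$. Let $i<n$. Since $i+1\le2i$, the cases $l=0$ and $l=1$ of \eqref{eq:inv} show that $S_i$ is $\Gamma_{i,1}$-invariant. On a coset of $B_{(i+1)u}$, the functions $f_I$ with $I$ of level $(i+1)u$ are constant multiples of characters of $B_{(i+1)u}$. These characters are distinct, because $\cP$ contains the coordinate functions. So the average of $S_i$ over such a coset is $S_{i+1}$. Lemma~\ref{lem:gibbs} yields
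\[
 \EE\log S_i(\alpha)\le\EE\log S_{i+1}(\alpha)+\delta_1^\tau(i).
\]
Let $F$ be the sum of $|f_I|^q$ over the balls $I\subseteq\tau$ of level $nu$. By H\"older's inequality, $S_n^{q/2}\le p^{(q/2-1)dnu}F$. Together with our hypothesis on $\tau$, this gives
\begin{equation}\label{eq:square}
 \EE\log|f(\alpha)|^q\le2qdu+\Bigl(\frac q2-1\Bigr)dnu+\frac q2\sum_{0\le i<n}\delta_1^\tau(i)+\EE\log F(\alpha).
\end{equation}

Next, let $F_i$ be the average of $F$ over the cosets of $B_{iu}$, so that $F_0=F$. Let $0\le i<kn$ and $l=\lfloor i/n\rfloor$. Then $i+1\le(l+1)n$, so $F_i$ is $\Gamma_{i,l}$-invariant by \eqref{eq:inv}. Moreover, $\Delta(B_{iu})-\Delta(\Gamma_{i,l})=\sum_{j>l}\delta_j^\tau(i)$. Lemma~\ref{lem:gibbs} therefore gives
\[
 \EE\log F_i(\alpha)-\Delta(B_{iu})\le\EE\log F_{i+1}(\alpha)-\Delta(B_{(i+1)u})-\sum_{j>l}\delta_j^\tau(i).
\]
Here $j>l$ is equivalent to $i<jn$. We sum over $i$ and apply Lemma~\ref{lem:gibbs} once more, to $B_{knu}\subseteq\Omega$. The result is
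\[
 \EE\log F(\alpha)-\Delta(B_0)\le\log\int_\Omega F-\sum_{j=1}^k\sum_{0\le i<jn}\delta_j^\tau(i).
\]
Since $\int_\Omega F\le\Sigma_{nu,kH}(f)$, the lemma follows from this, \eqref{eq:exact} and \eqref{eq:square}.
\end{proof}

The numbers $\delta_j^\tau(i)$ do not depend on $n$. If they were also independent of $i$, the last two terms in Lemma~\ref{lem:oneball} would add up to $n\Phi(\delta_1^\tau,\dots,\delta_k^\tau)$. We now show that the dependence on $i$ does no harm on logarithmic average over $n$.

Given $M$ and $L$, we call $\alpha\in\Omega$ \emph{broad} if there are $L$-spread balls $\tau_1,\dots,\tau_M$ of level $L$ such that $|f(\alpha)|\le p^{2dL}|f_{\tau_\nu}(\alpha)|$ for all $\nu$.

\begin{lemma}\label{lem:broad}
Let $0<\eps\le1$, let $M$ be as in Lemma~\ref{lem:BL}, and let $L\ge1$. There is $h_1\ge L$ such that, for all $H\ge h_1$ and all $f$,
\[
 \int_{\alpha\text{ broad}}|f|^q\le\frac12\max_{1\le h\le h_1}p^{(\eta+3\eps)h}\,\Sigma_{h,kH}(f).
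\]
\end{lemma}

\begin{proof}
Fix $u\ge L$ large enough for Lemma~\ref{lem:BL}. Let $Q$ be a large integer and $h_1:=Q^2u$. By the triangle inequality, each broad $\alpha$ lies in a set
\[
 Y=\{\alpha\in\Omega:|f(\alpha)|\le p^{2du}|f_{\tau_\nu}(\alpha)|\text{ for }1\le\nu\le M\},
\]
where $\tau_1,\dots,\tau_M$ are now $L$-spread balls of level $u$. There are at most $p^{dMu}$ such sets. Fix one with $\int_Y|f|^q>0$, and use it to define the numbers $\delta_j^{\tau_\nu}(i)$. For real $0\le x\le kQ^2$, put
\[
 G_j(x):=\frac1M\sum_{\nu=1}^M\int_0^x\delta_j^{\tau_\nu}(\lfloor y\rfloor)\dd y.
\]
These functions vanish at $0$ and are Lipschitz with constant $O(u)$. Lemma~\ref{lem:BL}, applied to each of the conditional laws described before Lemma~\ref{lem:oneball}, gives
\begin{equation}\label{eq:Gbound}
 \Phi(G_1(x),\dots,G_k(x))\le(\eta_0+\eps)ux.
\end{equation}
Averaging Lemma~\ref{lem:oneball} over $\nu$, we obtain for all integers $1\le n\le Q^2$ that
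\begin{equation}\label{eq:Psi}
 \log\frac{\int_Y|f|^q}{\Sigma_{nu,kH}(f)}\le2qdu+\Bigl(\frac q2-1\Bigr)dnu+\Psi(n),\qquad \Psi(x):=\frac q2G_1(x)-\sum_{j=1}^kG_j(jx).
\end{equation}

Since $G_j(x)\ll ux$, we have
\[
 \int_Q^{Q^2}\frac{G_j(jx)}{x^2}\dd x=j\int_{jQ}^{jQ^2}\frac{G_j(x)}{x^2}\dd x=j\int_Q^{Q^2}\frac{G_j(x)}{x^2}\dd x+O(u).
\]
Hence, by \eqref{eq:Gbound},
\[
 \int_Q^{Q^2}\frac{\Psi(x)}{x}\,\frac{\mathrm{d}x}{x}\le(\eta_0+\eps)u\ln Q+O(u).
\]
So some $x\in[Q,Q^2]$ satisfies $\Psi(x)\le(\eta_0+\eps+O(1/\ln Q))ux$. Take $n=\lfloor x\rfloor$, so that $\Psi(n)=\Psi(x)+O(u)$. If $Q$ is large enough, \eqref{eq:Psi} gives
\[
 \int_Y|f|^q\le p^{(\eta+2\eps)nu}\,\Sigma_{nu,kH}(f).
\]
We may also assume that $\eps Q\ge dM+1$, so that $p^{\eps nu}\ge2p^{dMu}$. The lemma follows on summing over the sets $Y$.
\end{proof}

\section{The narrow part}\label{sec:narrow}
We first show that a set without spread points lies near a hypersurface.

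\begin{lemma}\label{lem:dichotomy}
Let $M,R\ge1$ and $S\subseteq\ZZ_p^d$. Either $S$ contains $NR$-spread points $\xi_1,\dots,\xi_M$, or some primitive polynomial of degree at most $2^Md_0$ vanishes modulo $p^R$ on $S$.
\end{lemma}

\begin{proof}
Suppose that the second alternative fails. We choose the points one after another. For each set $\mathcal I$ of fewer than $N$ indices used so far, fix a primitive polynomial $P_{\mathcal I}$ of degree at most $d_0$ that vanishes at all $\xi_\nu$ with $\nu\in\mathcal I$. The product of these polynomials is primitive of degree at most $2^Md_0$. So we can choose the next point $\xi\in S$ with $v(P_{\mathcal I}(\xi))<R$ for all $\mathcal I$.

Take any indices $\nu_1<\dots<\nu_N$. The values of the $N$ polynomials $P_{\{\nu_1,\dots,\nu_{r-1}\}}$, $1\le r\le N$, at the corresponding points form a triangular matrix whose determinant has valuation less than $NR$. Hence the matrix of values of all monomials of degree at most $d_0$ at these points also has a determinant of valuation less than $NR$. By Cramer's rule, no primitive polynomial of degree at most $d_0$ vanishes modulo $p^{NR}$ at all $N$ points.
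\end{proof}

A \emph{slab of level $h$ and depth $c$} is a set
\[
 \{\xi+p^hy:\ y\in\ZZ_p^d,\ \lambda(y)\equiv0\bmod p^c\},
\]
where $\xi\in\ZZ_p^d$ and $\lambda$ is a primitive linear form. It lies in one ball of level $h$ and is a union of balls of level $h+c$.

\begin{lemma}\label{lem:cover}
Let $d_1,c_0\ge1$ and $T:=\binom{d+d_1}{d}$. Let $w\ge\max\{c_0,d_1\}$ be an integer and $w_i:=5^iw$. If $P$ is primitive of degree at most $d_1$, then $\{x\in\ZZ_p^d:v(P(x))\ge4w_T\}$ is covered by pairwise disjoint slabs with the following properties. Each has an index $1\le i\le T$, level $2w_i$ and depth $w_i+c_0$. No ball of level $2w_i$ contains two slabs of index $i$.
\end{lemma}

\begin{proof}
List the derivatives $\partial^\mu P$ with $|\mu|\le d_1$ as $P_1,\dots,P_T$, in order of non-increasing $|\mu|$, so that $P_T=P$. Let $v(P(x))\ge4w_T$. One of the Taylor coefficients $\partial^\mu P(x)/\mu!$ is a unit, and for this $\mu$ we have $v(\partial^\mu P(x))\le d_1<4w_1$. Follow a chain of first derivatives from $P$ to $\partial^\mu P$. Along it we find an index $i$ such that $x$ lies in the set
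\[
 Z_i:=\{z:\ v(P_i(z))\ge4w_i,\ \ \nabla P_i(z)\not\equiv0\bmod p^{4w_{i-1}}\}.
\]

If both $\xi$ and $\xi+p^{2w_i}y$ lie in $Z_i$, with $y\in\ZZ_p^d$, then Taylor's formula gives $\nabla P_i(\xi)\cdot y\equiv0\bmod p^{2w_i}$. We have $2w_i-4w_{i-1}\ge w_i+c_0$. So the part of $Z_i$ in any ball of level $2w_i$ is covered by one slab of level $2w_i$ and depth $w_i+c_0$. Since $3w_i+c_0\le2w_{i+1}$, any two of the slabs so obtained are nested or disjoint. We keep the maximal ones.
\end{proof}

\begin{lemma}\label{lem:slab}
Suppose that Theorem~\ref{thm:dec} holds for all systems in $d-1$ variables. Given $\cP$ and $\eps>0$, there are $C,c_0\ge1$ with the following property. Let $h,w\ge0$ and $c\ge k(h+w)+c_0$. Let $\sigma$ be a slab of level $h$ and depth $w+c_0$, contained in the ball $J$ of level $h$. Then
\[
 \|f_\sigma\|_c^q\le Cp^{(\eta+\eps)w}\sum_{\substack{I\subseteq J\\ I\text{ of level }h+w}}\|f_I\|_c^q.
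\]
\end{lemma}

\begin{proof}
Fix a primitive linear form $\lambda_0$, and identify its kernel $U_0\subseteq\ZZ_p^d$ with $\ZZ_p^{d-1}$. Let $\cP'$ consist of the polynomials with integral coefficients among the restrictions to $U_0$ of the elements of $\cP\otimes\QQ_p$. This is a system in $d-1$ variables. It contains the restrictions of all elements of $\cP$. Hence, for subspaces $W\subseteq U\subseteq U_0\otimes\kappa$, the numbers $c_j(U,W)$ for $\cP'$ are at least as large as those for $\cP$, and so $\eta(\cP')\le\eta$.

By hypothesis, there is $b\ge1$ with $D_{\cP'}(b)\le p^{(\eta+\eps)b}$. Choose $c_1\ge kb$ so large that the image of $B_{c_1}$ under restriction to $U_0$ contains $p^{-kb}\cP'$. Suppose that the coefficients of $f$ are supported on the set where $\lambda_0(x)\equiv0\bmod p^{c_1}$. We can move each $x$ into $U_0$ without changing it modulo $p^{c_1}$. On $B_{c_1}$, this changes neither $f$ nor any $f_I$ with $I$ of level $b$. Therefore
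\begin{equation}\label{eq:slabstep}
 \|f\|_{c_1}^q\le p^{(\eta+\eps)b}\,\Sigma_{b,c_1}(f).
\end{equation}
The support condition depends only on $\lambda_0$ modulo $p^{c_1}$. The set of primitive linear forms is compact, so finitely many of these residue classes cover it. Let $c_0$ be the largest of the corresponding numbers $c_1$.

Now let $\sigma$ be given, and choose one of these classes containing its linear form. If $0\le ib\le w$, then the intersection of $\sigma$ with a ball of level $h+ib$ is either empty or a slab of that level, with the same linear form and depth at least $c_0$. So we can apply rescaled versions of \eqref{eq:slabstep} $\lfloor w/b\rfloor$ times, and H\"older's inequality to the fewer than $b$ levels that remain. This gives
\[
 \|f_\sigma\|_c^q\le Cp^{(\eta+\eps)w}\sum_I\|f_{I\cap\sigma}\|_c^q,
\]
with $I$ as in the statement. As $b$ takes finitely many values, $C$ is independent of $\sigma$.

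Finally, $\sigma=\xi+\sigma_0$ for a subgroup $\sigma_0\supseteq p^c\ZZ_p^d$. So $f_{I\cap\sigma}(\alpha)$ is the average of $\psi(-\beta(\xi))f_I(\alpha+\beta)$ over the linear forms $\beta\in B_c$ with $\beta(\sigma_0)\subseteq\ZZ_p$. Hence $\|f_{I\cap\sigma}\|_c\le\|f_I\|_c$.
\end{proof}

\section{The induction}\label{sec:induction}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
We argue by induction on $d$. For $d=0$ we have $D(H)=1$. Let $d\ge1$, and suppose that the limit $\gamma$ in \eqref{eq:gamma} exceeds $\eta$. Fix $0<\eps\le1$ with $\eta\le\gamma-8\eps$.

We choose the parameters in the following order. Take $M$ from Lemma~\ref{lem:BL}, put $d_1:=2^Md_0$, and let $T$ be as in Lemma~\ref{lem:cover}. Take $C$ and $c_0$ from Lemma~\ref{lem:slab}. Let $w$ be a large integer, and put
\[
 w_i:=5^iw,\qquad R:=4w_T,\qquad L:=kNR.
\]
Finally, take $h_1\ge L$ from Lemma~\ref{lem:broad}. We claim that, for all $H\ge h_1$ and all $f$,
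\begin{equation}\label{eq:claim}
 \|f\|_{kH}^q\le\Theta:=\max_{1\le h\le h_1}p^{(\gamma-\eps)h}\,\Sigma_{h,kH}(f).
\end{equation}

By Lemma~\ref{lem:broad}, the broad points contribute at most $\Theta/2$. Consider a coset of $B_L$ in $B_{kH}$ that contains a point which is not broad. After absorbing a translation in the coefficients, we may treat this coset as $B_L$ itself.

For each ball $\tau$ of level $L$, the function $|f_\tau|$ is constant on $B_L$. Let $\mu$ be the largest of these constants, and call $\tau$ \emph{large} if $|f_\tau|\ge p^{-dL}\mu$. Then $|f|\le p^{2dL}|f_\tau|$ for every large $\tau$. So the union of the large balls does not contain $M$ points that are $L$-spread. Since $L\ge NR$, Lemma~\ref{lem:dichotomy} provides a primitive polynomial of degree at most $d_1$ that vanishes modulo $p^R$ on this union. We cover the union by slabs as in Lemma~\ref{lem:cover}. Let $S_i$ be the union of the slabs of index $i$, and let $S_0$ be the complement of all the slabs.

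The set $S_0$ is a union of balls of level $L$, none of which is large. So $|f_{S_0}|\le\mu$, and hence $\|f_{S_0}\|_L^q\le\Sigma_{L,L}(f)$. For $1\le i\le T$ we have $L\ge3kw_i+c_0$, so \eqref{eq:rescale} and Lemma~\ref{lem:slab} give
\[
 \|f_{S_i}\|_L^q\le D(2w_i)\sum_{\sigma\text{ of index }i}\|f_\sigma\|_L^q\le CD(2w_i)\,p^{(\eta+\eps)w_i}\,\Sigma_{3w_i,L}(f).
\]
If $w$ is large, then $D(2w_i)\le p^{2(\gamma+\eps)w_i}$, and therefore
\[
 D(2w_i)\,p^{(\eta+\eps)w_i}\le p^{3(\gamma-\eps)w_i-2\eps w_i}.
\]
We combine the $T+1$ pieces by H\"older's inequality and sum over the cosets under consideration. Their total contribution to $\|f\|_{kH}^q$ is at most
\[
 (T+1)^{q-1}\bigl(p^{-(\gamma-\eps)L}+CTp^{-2\eps w}\bigr)\Theta.
\]
Here $\gamma-\eps>0$, and $C$ and $T$ do not depend on $w$. So this is at most $\Theta/2$ for large $w$, which proves \eqref{eq:claim}.

By \eqref{eq:claim} and \eqref{eq:rescale},
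\[
 D(H)\le\max_{1\le h\le h_1}p^{(\gamma-\eps)h}D(H-h)\qquad(H\ge h_1).
\]
It follows that $D(H)\ll p^{(\gamma-\eps)H}$, which contradicts \eqref{eq:gamma}.
\end{proof}

\section{Counting solutions}\label{sec:counting}
We return to the algebra $A$. The two lemmas of this section together make up Theorem~\ref{thm:main}.

\begin{lemma}
We have $J(X)\ll X^{E_\CC+\eps}$.
\end{lemma}

\begin{proof}
Identify $V$ with $\QQ^d$ by means of the $\omega_i$. For $1\le j\le k$, consider the forms $x\mapsto\ell(x^j)$, where $\ell:A\to\QQ$ is linear. Let $\cP_j^\ZZ$ consist of those that have integer coefficients. Since
\[
 \partial_w\,\ell(x^j)=j\,\ell(wx^{j-1}),
\]
the modules $\cP_j:=\cP_j^\ZZ\otimes\ZZ_p$ form a system for every prime $p>k$. The numbers $c_j(U,W)$ can be defined for $\cP_j^\ZZ\otimes\kappa$ over any field $\kappa$. Over $\CC$, the last display and polarization show that $c_j(U,W)=\dim(WU^{j-1})$.

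Prescribe $\dim U$, $\dim W$ and upper bounds for $c_1(U,W),\dots,c_k(U,W)$. These are rank conditions, so they define a closed subscheme of a flag scheme over $\ZZ$. If it has no complex point, then it has no point over any field of large enough characteristic. There are only finitely many such subschemes. With $q=2s$, we can therefore fix a prime $p>k$ such that $\eta(\cP)\le E_\CC-d$.

Let $H$ be minimal with $p^H>2X$, and let $f(\alpha)=\sum_{x\in\cB(X)}\psi(\alpha(x))$. By orthogonality, $\|f\|_{kH}^{2s}$ counts the tuples in $\cB(X)^{2s}$ that satisfy
\[
 \sum_{i=1}^s\bigl(\phi(x_i)-\phi(x_{s+i})\bigr)\equiv0\bmod p^{kH}\qquad\text{for all }\phi\in\cP.
\]
These include all solutions of \eqref{eq:system}. Each ball of level $H$ contains at most one point of $\cB(X)$, so Theorem~\ref{thm:dec} yields
\[
 J(X)\le D(H)\,\#\cB(X)\ll X^{E_\CC+\eps}.\qedhere
\]
\end{proof}

The lower bound is a version of the constructions in \cite{PPW} and \cite{GOZZ}.

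\begin{lemma}
We have $J(X)\gg X^{E_\QQ}$.
\end{lemma}

\begin{proof}
Let $W\subseteq U\subseteq V$ be subspaces. Write $U=V_1\oplus W$ and $V=V_0\oplus U$, and choose bases of $V_0$, $V_1$ and $W$ inside $\ZZ\omega_1+\dots+\ZZ\omega_d$. All variables below have integer coordinates in these bases, bounded by a small constant times $X$.

Fix $z\in V_0$ and $y_1,\dots,y_s\in V_1$. For $w_1,\dots,w_s\in W$, the element
\[
 \sum_{i=1}^s\bigl((y_i+w_i)^j-y_i^j\bigr)
\]
lies in a fixed lattice in $WU^{j-1}$ and has size $O(X^j)$. By Cauchy's inequality, there are
\[
 \gg X^{2s\dim W-\sum_jj\dim(WU^{j-1})}
\]
pairs of tuples $(w_i)$ and $(w_i')$ for which these elements agree for all $1\le j\le k$. By the binomial theorem, $x_i=z+y_i+w_i$ and $x_{s+i}=z+y_i+w_i'$ then solve \eqref{eq:system}. There are $\gg X^{d-\dim U+s(\dim U-\dim W)}$ choices of $z$ and the $y_i$, and different choices give different solutions. The resulting exponent is the one attached to $(U,W)$ in \eqref{eq:E}.
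\end{proof}

\section{Evaluating the exponent}\label{sec:exponent}

\begin{lemma}\label{lem:borel}
Let a connected commutative linear algebraic group over $\CC$ act linearly on $V\otimes\CC$, in such a way that all the numbers $\dim(WU^{j-1})$ are preserved. Then the maximum defining $E_\CC$ is attained at a pair of invariant subspaces.
\end{lemma}

\begin{proof}
The numbers $\dim(WU^{j-1})$ are lower semicontinuous in $(U,W)$. So the maximizing pairs with given dimensions form a closed invariant subset of a flag variety. By Borel's theorem \cite[Theorem~10.4]{Borel}, a connected solvable linear algebraic group acting on a non-empty complete variety has a fixed point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
For (1), let $(\CC^\times)^r$ act by scaling the variables $t_i$. The invariant subspaces of $V\otimes\CC$ are spanned by monomials, so $E_\QQ=E_\CC$.

For (2), the Nullstellensatz gives a maximizing pair defined over some number field $K_0$. Let $K\supseteq K_0$ have degree $n$. Extend the pair to $K$ and regard it as a pair of $\QQ$-subspaces of $V\otimes K$. This multiplies all dimensions by $n$, so the counting function is $\gg X^{nE_\CC}$.

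For the upper bound, note that $(A\otimes K)\otimes\CC\cong(A\otimes\CC)^n$. The group $(\CC^\times)^n$ acts on $(V\otimes\CC)^n$ by multiplication, and Lemma~\ref{lem:borel} applies. The invariant subspaces are direct sums of subspaces of the $n$ factors, and every term in \eqref{eq:E} is additive for such sums. Hence the upper exponent in Theorem~\ref{thm:main} is $nE_\CC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modg}]
Here $V=A=\QQ[t]/(g)$. The unit group of $A\otimes\CC$ is connected and acts by multiplication. It spans $A\otimes\CC$, so Lemma~\ref{lem:borel} shows that $E_\CC$ is attained at a pair of ideals. Now
\[
 A\otimes\CC\cong\prod_{i=1}^r\CC[z]/(z^{m_i}).
\]
In a factor $\CC[z]/(z^m)$, a nested pair of ideals has the form $U=(z^a)$, $W=(z^{a+b})$ with $a,b\ge0$ and $a+b\le m$. Then $WU^{j-1}=(z^{aj+b})$, so this factor contributes
\[
 m+(s-1)(m-a)+s(m-a-b)-\sum_{j=1}^kj\max\{0,m-aj-b\}
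\]
to \eqref{eq:E}. This is the expression in \eqref{eq:Em}, and hence $E_\CC=E$. Conjugate roots have the same multiplicity, so we may choose the same optimal $(a,b)$ for all of them. The ideals are then defined over $\QQ$, which gives $E_\QQ=E$.
\end{proof}

For the last two proofs, we write $k^*:=k(k+1)/2$.

\begin{proof}[Proof of Corollary~\ref{cor:modg}]
Inspection of \eqref{eq:Em} gives $E(m)=m\max\{s,2s-k^*\}$ for $m\le2$. The pair $(a,b)=(0,m)$ shows that always $E(m)\ge sm$. If $m\ge3$, the pair $(1,m-3)$ gives $E(m)\ge sm+s-3$, so the bound in (1) fails for $4\le s\le k^*$. This proves (1).

The pair $(0,0)$ gives the value $m(2s-k^*)$. It is optimal if and only if
\[
 (2s-1)a+sb\ge\sum_{j=1}^kj\min\{m,aj+b\}
\]
for all admissible $(a,b)$. Since $\min\{m,aj+b\}\le a\min\{m,j\}+b$, it is enough to test $(0,1)$ and $(1,0)$. These two cases give the condition in (2), which is most restrictive for the largest multiplicity.
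\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Here $A=\QQ[t]$ and $d=e+1$. Pairs with $W=0$ contribute at most $sd$ to $E_\CC$. Otherwise, let $a=\dim U$ and $b=\dim W$. The non-zero elements of $U$ have exactly $a$ different degrees, and those of $W$ have $b$. Any non-empty finite sets $S,S'\subseteq\ZZ$ satisfy $\#(S+S')\ge\#S+\#S'-1$. Hence $\dim(WU^{j-1})\ge b+(j-1)(a-1)$, and the pair contributes at most
\[
 d+(s-1)a+(s-k^*)b-(a-1)\sum_{j=1}^kj(j-1).
\]
This is an affine function on the triangle $1\le b\le a\le d$, so it suffices to examine the vertices.

At $(a,b)=(d,d)$ the value is $2sd-\sum_jj(je+1)$. At $(d,1)$ the value is no larger than this if $s\ge k^*$, and it is less than $sd$ otherwise. If $e\ge1$, there is a third vertex $(1,1)$, where the value is
\[
 sd-(s-1)(e-1)-(k^*-1)\le sd.
\]
The result now follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{GOZZ23}

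\bibitem[Bor91]{Borel}
A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Graduate Texts in Mathematics 126, Springer, 1991.

\bibitem[BD15]{BD}
J.~Bourgain and C.~Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math. (2)} 182 (2015), 351--389.

\bibitem[BDG17]{BDGuo}
J.~Bourgain, C.~Demeter and S.~Guo, Sharp bounds for the cubic Parsell--Vinogradov system in two dimensions, \emph{Adv. Math.} 320 (2017), 827--875.

\bibitem[BDG16]{BDG}
J.~Bourgain, C.~Demeter and L.~Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, \emph{Ann. of Math. (2)} 184 (2016), 633--682.

\bibitem[BG11]{BG}
J.~Bourgain and L.~Guth, Bounds on oscillatory integral operators based on multilinear estimates, \emph{Geom. Funct. Anal.} 21 (2011), 1239--1295.

\bibitem[CC09]{CC}
E.~A. Carlen and D.~Cordero-Erausquin, Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities, \emph{Geom. Funct. Anal.} 19 (2009), 373--405.

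\bibitem[Chr13]{Christ}
M.~Christ, The optimal constants in H\"older--Brascamp--Lieb inequalities for discrete commutative groups, arXiv:1307.8442.

\bibitem[GN14]{GN}
Y.~Geng and C.~Nair, The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages, \emph{IEEE Trans. Inform. Theory} 60 (2014), 2087--2104.

\bibitem[GOZZ23]{GOZZ}
S.~Guo, C.~Oh, R.~Zhang and P.~Zorin-Kranich, Decoupling inequalities for quadratic forms, \emph{Duke Math. J.} 172 (2023), 387--445.

\bibitem[GZ19]{GZ}
S.~Guo and R.~Zhang, On integer solutions of Parsell--Vinogradov systems, \emph{Invent. Math.} 218 (2019), 1--81.

\bibitem[GZK20]{GZK}
S.~Guo and P.~Zorin-Kranich, Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems, \emph{Adv. Math.} 360 (2020), 106889.

\bibitem[PPW13]{PPW}
S.~T. Parsell, S.~M. Prendiville and T.~D. Wooley, Near-optimal mean value estimates for multidimensional Weyl sums, \emph{Geom. Funct. Anal.} 23 (2013), 1962--2024.

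\bibitem[Woo16]{W16}
T.~D. Wooley, The cubic case of the main conjecture in Vinogradov's mean value theorem, \emph{Adv. Math.} 294 (2016), 532--561.

\bibitem[Woo19]{W19}
T.~D. Wooley, Nested efficient congruencing and relatives of Vinogradov's mean value theorem, \emph{Proc. London Math. Soc. (3)} 118 (2019), 942--1016.

\bibitem[Woo26a]{W26a}
T.~D. Wooley, Efficient congruencing in $\ZZ[t]$ modulo $t^2$, arXiv:2611.03487.

\bibitem[Woo26b]{W26b}
T.~D. Wooley, The main conjecture for a Vinogradov subsystem, arXiv:2610.05515.

\end{thebibliography}

\end{document}
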